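\documentclass[11pt]{llncs}
\usepackage{amsmath,amssymb}
\let\oldendproof\endproof
\def\endproof{\qed\oldendproof}
\newcommand{\tin}{\mathsf{in}}
\newcommand{\tout}{\mathsf{out}}

\begin{document}

\title{Near-Optimal Distance Labels for Median Graphs and Other Media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We show that the vertices of any $n$-vertex median graph can be given labels of $O(\log^2 n\,(\log\log n)^5)$ bits so that the distance between two vertices is determined by their two labels alone. Trees already require $\Omega(\log^2 n)$ bits, and polylogarithmic labels were previously known only for special cases such as cube-free median graphs. More generally, a medium (partial cube) with at most $w$ pairwise crossing tokens embeds isometrically in an integer lattice with $O(w\log n)$ nonzero coordinates per state. This gives labels of $O(w\log^2 n)$ bits, which for $3\le w\le n^{1/8}$ is optimal to within a factor of $O(\log w)$.
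\end{abstract}

\section{Introduction}

A {\em medium}~\cite{Fal,FalOvc} is a system of states acted on by reversible tokens. Its states can be identified with the members of a {\em well-graded} family of sets: a family in which any two members $S$ and $Q$ are joined by a sequence of $|S\triangle Q|$ insertions and deletions of single elements that stays within the family. The transition graphs of media are the {\em partial cubes}, the isometric subgraphs of hypercubes.

Eppstein and Falmagne~\cite{EppFal} showed how to tabulate all distances in an $n$-state medium in time $O(n^2)$. Much of the appeal of media is that such a table should be unnecessary, because the distance between two states can be read from the sets representing them. But those sets may take $n-1$ bits each, even when the medium is a path, and Eppstein~\cite{Epp11} discusses the search for more concise descriptions. The question can be made precise as follows. A {\em distance labeling scheme}~\cite{Pel,GPPR} for a class of media assigns a bit string to each state of each medium in the class, and has a single decoder that computes the distance between two states from their two strings. The decoder is told nothing else about the medium. How short can the strings be?

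Each token splits the states into two halfspaces, and two tokens {\em cross} if all four intersections of their halfspaces are nonempty. The {\em crossing width} $w$ of a medium is the largest size of a set of pairwise crossing tokens. Here are some examples.

\begin{description}
\item[{\bf Trees.}] These are the media with $w=1$. Their optimal label length is $\Theta(\log^2 n)$~\cite{Pel,GPPR}.

\medskip
\item[{\bf Hyperplane arrangements.}] Parallel hyperplanes do not cross, so the cells of an arrangement with $w$ directions form a medium of crossing width at most~$w$.

\medskip
\item[{\bf Median graphs.}] A graph is {\em median} if every three vertices have a unique vertex lying on shortest paths between each two of them. Median graphs are the skeleta of CAT(0) cube complexes. They include the media of the independent sets of a graph, of the down-sets of a partial order, and of the binary trees of bounded height. Here $w$ is the {\em dimension}, that of the largest hypercube in the graph, and may be as large as $\log_2 n$.
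\end{description}

Labels of $O(\log^2 n)$ bits are known for certain planar median graphs~\cite{CDV}. Chepoi, Labourel, and Ratel~\cite{CLR} obtained $O(\log^3 n)$ bits for median graphs of dimension two, leaving higher dimensions open. Berg\'e, Ducoffe, and Habib~\cite{BDH} gave a distance oracle of polylogarithmic size per vertex for all median graphs. As they point out, it is not a labeling scheme, because a query reads the data of other vertices as well. The natural approach of embedding the graph in a product of few trees is blocked by examples of Chepoi and Hagen~\cite{CheHag}, which have bounded degree and dimension but need arbitrarily many trees. To our knowledge no polylogarithmic scheme was known even in dimension three.

\section{New Results}

Our first result (Theorem~\ref{thm:sparse}) is an isometric embedding of any medium in an integer lattice, in which each state has only $O(w\log n)$ nonzero coordinates. The dimension of the lattice may be large. The embedding gives labels of $O(w\log^2 n)$ bits, which is optimal for median graphs of any fixed dimension. It also replaces the all-pairs table of~\cite{EppFal} by a structure of size $O(nw\log n)$. Eppstein~\cite{Epp05} used matchings to minimize the dimension of a lattice embedding, and we use matchings for a different objective. For trees our embedding plays the role of a heavy path decomposition~\cite{SleTar}.

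Second, we compress these labels. Our main result (Theorem~\ref{thm:main} and Corollary~\ref{cor:median}) is that median graphs of every dimension have labels of $O(\log^2 n\,(\log\log n)^5)$ bits. Thus, up to a power of $\log\log n$, median graphs are no harder to label than trees. A state may have about $\log^2 n$ nonzero coordinates, so there is room to store only a few bits of each. The decoder will nevertheless determine, for every coordinate, which of two states has the larger value.

Finally, we show (Theorem~\ref{thm:lower}) that general media need $\Omega(w\log^2 n/\log w)$ bits for $3\le w\le n^{1/8}$, and $\Omega(n^{1/3})$ bits when $w$ is unrestricted. So the linear dependence on $w$ is necessary, and polylogarithmic labels do not extend to all media.

\section{Preliminaries}

Logarithms are binary, except that $\ln$ is the natural logarithm. Fix a medium with $n$ states, and choose one state as its root. From each pair of mutually reverse tokens, call {\em positive} the one that leads away from the root, and let $P$ be the set of positive tokens. We identify each state with the set of positive tokens on a shortest path to it from the root. These sets form a well-graded family~\cite{FalOvc,EppFal}, the root is $\emptyset$, and
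$$d(S,Q)=|S\triangle Q|=|S|+|Q|-2|S\cap Q|.$$
Each member of $P$ labels an edge of any spanning tree of the transition graph, so $|P|<n$. From now on ``token'' means positive token.

Let $H_t$ be the set of states containing token $t$. Distinct tokens have distinct sets $H_t$, because some transition changes $t$ and nothing else. We order the tokens by writing $s\prec t$ when $H_t\subsetneq H_s$. Every state is closed downward in this order, and so meets each chain in a prefix, possibly empty. Every chain is contained in some state, namely any state containing its last token.

For $P'\subseteq P$, let $w(P')$ be the largest size of a pairwise crossing subset of $P'$. Thus $w=w(P)$. Let $\kappa$ be the number of pairwise crossing subsets of $P$, including the empty set and the singletons. Clearly $2^w\le\kappa$.

\begin{lemma}
\label{lem:antichain}
An antichain of $P'$ that is contained in a state has at most $w(P')$ members.
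\end{lemma}

\begin{proof}
For two members $s$ and $t$, the given state lies in both $H_s$ and $H_t$, and the root lies in neither. Incomparability supplies the other two intersections. So $s$ and $t$ cross.
\end{proof}

The only special property of median graphs that we need is the following.

\begin{lemma}[Bandelt et al.~\cite{BCDK}; see also~\cite{BDH}]
\label{lem:median}
In a median graph, $\kappa=n$.
\end{lemma}

We also use three standard facts.
\begin{enumerate}
\item Given a finite partial order, form a bipartite graph on a left and a right copy of it, joining $s$ on the left to $t$ on the right when $s\prec t$. Matchings correspond to partitions into chains, in which the unmatched right vertices are the first elements of the chains. A maximum matching leaves unmatched as many right vertices as there are elements in a largest antichain~\cite{Ful}.
\item The sets of right vertices that can be matched simultaneously are the independent sets of a matroid. Complements of the bases of a matroid are the bases of another matroid. For any weights on the elements of a matroid, a base of maximum weight contains a maximal independent subset of each set of the form $\{t:\mbox{weight}(t)\ge\theta\}$~\cite{Oxl}.
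\item For any two bases $B$ and $B^*$ of a matroid, there is a bijection $\pi$ from $B\setminus B^*$ to $B^*\setminus B$ such that $B-t+\pi(t)$ is a base for every $t$~\cite{Bru}.
\end{enumerate}

\section{Sparse Coordinates}

Any partition of $P$ into chains gives lattice coordinates $x_C(S)=|S\cap C|$, one for each chain $C$. Since $S\cap C$ and $Q\cap C$ are both prefixes of $C$,
$$d(S,Q)=\sum_C|x_C(S)-x_C(Q)|.$$
We want each state to meet few chains. We first achieve this on average, by a harmonic sum like the one in Lomonosov's bound for cross-free set families (see~\cite{KPT}). We then pass from the average to the maximum by a local search, in the spirit of those used for spanning trees of low degree~\cite{FurRag}.

Fix a nonempty $P'\subseteq P$. A {\em start set} is the set of first tokens in a partition of $P'$ into the fewest possible chains. By the first two facts above, start sets are the bases of a matroid. A partition with start set $B$ has exactly $|B\cap S|$ chains that meet state $S$.

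\begin{lemma}
\label{lem:average}
For every probability distribution $\mu$ on the states, there is a start set $B^*$ with $\sum_{t\in B^*}\mu(H_t)\le 1+w(P')\ln n$.
\end{lemma}

\begin{proof}
Give token $t$ the weight $\mu(H_t)$, and let $B^*$ be the complement of a maximum weight base in the matroid of matchable sets. For $\theta>0$ the set $X_\theta=\{t\in P':\mu(H_t)\ge\theta\}$ is closed downward. So a matching whose right vertices lie in $X_\theta$ also has its left vertices in $X_\theta$. By the first two facts, $|B^*\cap X_\theta|$ is the size of a largest antichain in $X_\theta$.

By Lemma~\ref{lem:antichain}, each state lies in at most $w(P')$ of the sets $H_t$ of such an antichain. Each of these sets has measure at least $\theta$, so the antichain has at most $w(P')/\theta$ members. It also has fewer than $n$ members. Therefore
$$\sum_{t\in B^*}\mu(H_t)=\int_0^1|B^*\cap X_\theta|\,d\theta\le\int_0^{1/n}n\,d\theta+\int_{1/n}^1\frac{w(P')}{\theta}\,d\theta=1+w(P')\ln n,$$
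as claimed.
\end{proof}

\begin{theorem}
\label{thm:sparse}
Any $P'\subseteq P$ can be partitioned, in polynomial time, into chains so that each state meets at most $2w(P')\ln n+\log n+3$ of them. In particular, every medium embeds isometrically in an integer lattice with $O(w\log n)$ nonzero coordinates per state.
\end{theorem}

\begin{proof}
For a start set $B$ let $\Phi(B)=\sum_S2^{|B\cap S|}$. Begin with any start set. As long as exchanging one token for another gives a start set and decreases $\Phi$ by at least $\Phi/2n$, make the exchange. Since $n\le\Phi\le n2^n$, this stops after $O(n^2)$ steps. Each candidate exchange is tested by a matching computation.

Let $B$ be the final start set, put $\mu(S)=2^{|B\cap S|}/\Phi(B)$, and take $B^*$ from Lemma~\ref{lem:average}. Replacing $t\in B$ by $t'\notin B$ doubles the terms of the states containing only $t'$, halves the terms of those containing only $t$, and leaves the other terms alone. It therefore changes $\Phi$ by at most $\Phi(B)\bigl(\mu(H_{t'})-\mu(H_t)/2\bigr)$. Apply this to the exchanges $t'=\pi(t)$ of the third fact. Since the search has stopped,
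$$\mu(H_t)\le2\mu(H_{\pi(t)})+1/n\qquad(t\in B\setminus B^*).$$
Summing, and including the tokens of $B\cap B^*$, gives
$$\sum_S\mu(S)\,|B\cap S|=\sum_{t\in B}\mu(H_t)\le2\sum_{t\in B^*}\mu(H_t)+1\le2w(P')\ln n+3.$$
By the definition of $\mu$, the left side equals $\log\Phi(B)$ minus the entropy of $\mu$. That entropy is at most $\log n$, and $|B\cap S|\le\log\Phi(B)$ for every $S$.
\end{proof}

\begin{corollary}
\label{cor:simple}
Media of crossing width $w$ have distance labels of $O(w\log^2 n)$ bits. For median graphs of any fixed dimension, the optimal label length is $\Theta(\log^2 n)$.
\end{corollary}

\begin{proof}
List the indices and values of the nonzero coordinates. The lower bound is the one for trees~\cite{GPPR}.
\end{proof}

The table of~\cite{EppFal} allows tokens and their reverses to have arbitrary lengths, and also supplies the first step of a shortest path. Both features can be kept.

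\begin{corollary}
A medium with given token lengths can be stored in $O(nw\log n)$ words so that the distance from $S$ to $Q$, and the first step of a shortest path, can be found in time $O(w\log n)$.
\end{corollary}

\begin{proof}
With each prefix $S\cap C$, store the total length of its tokens and the total length of their reverses. Merging the lists of $S$ and $Q$ then gives the distance. States are closed downward, so a step from $S$ toward $Q$ either removes the last token of $S\cap C$ or adds the first token of $C\setminus S$, for a chain $C$ on which $S$ and $Q$ differ. This leaves $O(w\log n)$ candidates. We look them up in a perfect hash table of the transitions, of which there are at most $n\log n$~\cite{EppFal}.
\end{proof}

\section{Levels and Names}

For median graphs, Corollary~\ref{cor:simple} gives $O(\log^3 n)$ bits. Each chain costs $\log n$ bits twice, once for its name and once for the length of the prefix. In this section and the next we reduce both costs. Assume that $n$ is large, and put
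$$L=\log(n+\kappa),\qquad \ell=\log L,\qquad I=\lceil\log\log n\rceil=O(\ell),\qquad b_i=2^{2^i}.$$
All integers in a label are written in a self-delimiting code, at a constant factor in length.

We construct sets $P=P_0\supseteq P_1\supseteq\cdots\supseteq P_I$. Given $P_i$, partition it by Theorem~\ref{thm:sparse} into the {\em chains of level $i$}. If $i<I$, choose for each of these chains an independent uniform residue modulo $b_i$, and {\em promote} the tokens whose positions in the chain have that residue. The promoted tokens form $P_{i+1}$. Nothing is promoted at level $I$. At every level a run of consecutive unpromoted tokens has length less than $b_i$; for $i=I$ this holds because $b_I\ge n$.

\begin{lemma}
\label{lem:levels}
With probability at least $1-I/n$, we have $w(P_i)\le4L/2^i$ for all $i\le I$.
\end{lemma}

\begin{proof}
For $i=0$ this follows from $2^w\le\kappa$. Given $P_i$, let $k=\lceil2L/2^i\rceil$. A pairwise crossing set of $k$ tokens of $P_i$ has its members in distinct chains, so it is promoted entirely with probability $b_i^{-k}\le2^{-2L}$. There are at most $\kappa\le2^L$ such sets. Hence, except with probability $2^{-L}\le1/n$, we have $w(P_{i+1})\le k-1<4L/2^{i+1}$.
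\end{proof}

Fix an outcome for which these bounds hold. Since $2^i\le2\log n\le 2L$, Theorem~\ref{thm:sparse} shows that each state meets at most
$$K_i=O(2^{-i}L\log n)$$
chains of level $i$. Put $K=\sum_iK_i=O(L\log n)$. We may assume that $K\ge\log n$, and we have $\log K=O(\ell)$.

Next we define weights $\omega_i$ on $P_i$. Let $\omega_0=1$. For a token $t$ promoted at level $i$, let $\omega_{i+1}(t)$ be the total $\omega_i$-weight of $t$ and of the run of unpromoted tokens immediately before it in its chain. By induction, $\omega_i\le b_i/2$. For a chain $C$ of level $i$, the {\em tail} of $S$ on $C$ is the part of $S\cap C$ after its last promoted token, or all of $S\cap C$ if it has no promoted token. Let $r_C(S)$ be the $\omega_i$-weight of the tail. The length and weight of a tail can both be written in $O(2^i)$ bits.

\begin{lemma}
\label{lem:tails}
For states $S$ and $Q$, the number $|S\cap Q|$ is a sum over the chains $C$, of all levels, that meet both states. The term for $C$ is $r_C(S)$ if $x_C(S)\le x_C(Q)$, and $r_C(Q)$ otherwise.
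\end{lemma}

\begin{proof}
The set $X=S\cap Q$ meets each chain in the shorter of the two prefixes. By the definition of the weights,
$$\omega_i(X\cap P_i)=\omega_{i+1}(X\cap P_{i+1})+\sum_{C\ {\rm of\ level}\ i}r_C(X),$$
where the first term on the right is zero for $i=I$. Sum over $i$.
\end{proof}

The label of $S$ will hold $|S|$ and one {\em entry} for each chain that $S$ meets, grouped by level. The entry includes the length and weight of the tail. These fields take
\begin{equation}
\label{eq:tails}
O\Bigl(\sum_i2^iK_i\Bigr)=O(\ell L\log n)
\end{equation}
bits in all. By Lemma~\ref{lem:tails}, it remains to let the decoder recognize the common chains of two states, and compare their prefixes. We deal with recognition first.

\begin{lemma}
\label{lem:names}
With $O(\ell K)$ further bits per label, the decoder can determine which entries in the labels of two states refer to the same chain.
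\end{lemma}

\begin{proof}
We treat each level $i$ separately. Define the {\em scale} of a token $t$ to be $\lfloor\log|H_t|\rfloor$. Let $C$ be a chain with first token $t$, and let $q(C)$ be the scale of $t$. If $t$ has predecessors in $P_i$, choose one, $s$, with $|H_s|$ minimum. Let $p(C)$ be the scale of $s$, and call the chain containing $s$ the {\em parent} of $C$. If $t$ has no predecessor, then $C$ has no parent and we put $p(C)=\lfloor\log n\rfloor+1$. A state that meets $C$ also meets its parent. The parent relation is acyclic, since the first token of the parent precedes $t$.

Number consecutively the chains that have the same parent (or none) and the same values $p$ and $q$. We claim that there are at most $2^{p-q+1}K_i$ of them. Let $X=H_u$, where $u$ is the first token of scale $p$ in the parent. If there is no parent, let $X$ be the set of all states. In both cases $|X|<2^{p+1}$. For the first token $t$ of any chain being counted, $H_t\subseteq X$ and $|H_t|\ge2^q$. No state lies in more than $K_i$ of these sets $H_t$, and the claim follows.

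The entry for $C$ holds a pointer to the entry for its parent in the same label, the values $p(C)$ and $q(C)$, and the number of $C$. Two entries refer to the same chain exactly when their parents do (or both have none) and their other three fields agree. The decoder can test this recursively. The fields take $O(\ell+p(C)-q(C))$ bits.

To bound the sum of $p(C)-q(C)$ over the chains that meet $S$, fix an integer $j$ with $0\le j\le\log n$, and consider those chains with $q(C)\le j<p(C)$. Their first tokens form an antichain. For if $t\prec t'$ were two of them, then $t'$ would have a predecessor of scale at most $j$, and its chain would have $p\le j$. By Lemma~\ref{lem:antichain} there are at most $w(P_i)$ such chains for each $j$. So the sum is at most $w(P_i)(1+\log n)=O(2^{-i}L\log n)$. Adding over the levels gives the result.
\end{proof}

\section{Comparing Prefixes}

If two prefixes of a chain contain the same promoted tokens, we can compare them by the lengths of their tails. Otherwise they differ in a promoted token, and we would like to detect this on the chain of the next level that contains it. Knowing which prefix of that chain is longer is not enough, because the two states may differ there only in unrelated tokens. So the decoder will also find a token on which the states differ, described once from the viewpoint of each state. Each label can then answer for its own side of this token by a single threshold.

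We need some definitions. A state $S$ has two {\em rays} on a chain $C$. The {\em upper ray} is $C\setminus S$ in increasing order, and the {\em lower ray} is $C\cap S$ in decreasing order. The words {\em before} and {\em beyond} refer to the direction of the ray under discussion. If $x_C(S)<x_C(Q)$, we call $C\cap(Q\setminus S)$ the {\em gap}. It is an initial segment both of the upper ray of $S$ and of the lower ray of $Q$.

Let $C$ have level $i$. The {\em color} of a promoted token of $C$ is the chain of level $i+1$ that contains it. Since $C$ is contained in a state, at most $K$ colors occur on $C$. Assign them {\em ranks} $1,2,\ldots$ by a uniformly random permutation, independently for each chain. A color is a {\em record} of a ray if it occurs on the ray, and its rank is smaller than those of all colors occurring before its first occurrence. We write $A_1,A_2,\ldots$ for the records of a ray in order of appearance, and $f_1,f_2,\ldots$ for their first tokens on the ray. This use of random ranks is the one familiar from randomized search trees~\cite{SeiAra}.

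\begin{lemma}
\label{lem:records}
With probability at least $1-1/n$, every state has $O(\ell K)$ records in total, on the rays of the chains that it meets.
\end{lemma}

\begin{proof}
Fix a state and consider its upper rays. The $j$th distinct color on a ray is a record with probability $1/j$. These events are independent, both within a ray and between chains. So the number of records is a sum of independent indicators, with mean at most $R=K(1+\ln K)$. By the Chernoff bound it exceeds $6R$ with probability at most $2^{-6R}\le n^{-6}$. The same holds for lower rays. Take a union bound.
\end{proof}

The {\em offset} of an unpromoted token is its position, counting upward from $1$, in its maximal run of unpromoted tokens. The {\em anchors} of a ray of level $i$ are those of the following tokens that exist:
\begin{enumerate}
\item the first token of the ray;
\item for $h=0,1,\ldots,2^i-1$, the first token of the ray that comes before all its promoted tokens and has offset divisible by $2^h$;
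\item the tokens $f_1,f_2,\ldots$;
\item the last token of the ray.
\end{enumerate}
An anchor is specified by a {\em tag}, consisting of its item number in this list and, where needed, the index $h$ or $j$. We order tags as listed. A larger tag never specifies an earlier token of the ray.

An {\em address} on a ray consists of a {\em type} and a {\em key}, and names a token of the ray. A type is a word of the form $\tout^a\tin^b$, with $a,b\ge0$. Addresses are defined recursively from level $I$ downward, on the rays of every state and every chain, whether or not the state meets the chain.
\begin{itemize}
\item For the empty type, a key is the tag of an anchor, and the address names that anchor.
\item Consider a type $\sigma e$ with last letter $e$, and a ray of $S$ on $C$. A key is a pair $(j,\alpha)$, where $A_j$ is a record of the ray, and $(\sigma,\alpha)$ is an address on the ray of $S$ on $A_j$ that has the same direction. Suppose that $(\sigma,\alpha)$ names $y$. If $e=\tin$, let $z$ be the nearest token of $C\cap A_j$ at or before $y$. If $e=\tout$, let $z$ be the nearest such token at or beyond $y$. The pair is accepted as a key if $z$ exists, lies on the given ray of $C$, and comes before $f_{j+1}$ when there is such a token. The address then names $z$.
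\end{itemize}
We order the keys of each type lexicographically. Addresses are not stored in the labels; the decoder will compute the ones it needs.

\begin{lemma}
\label{lem:monotone}
There are $O(\ell^2)$ types, and each key has $O(\ell^2)$ bits. For a fixed ray and type, increasing the key never moves the named token to an earlier place on the ray.
\end{lemma}

\begin{proof}
A type has length at most $I$. A key consists of at most $I$ record indices and a tag, each of $O(\ell)$ bits. We have already noted monotonicity for the empty type. For a longer type and a fixed $j$, it follows by induction, since each of the two ways of passing from $y$ to $z$ is monotone. A token named with first index $j$ has color $A_j$ and lies on the ray, so it is at or beyond $f_j$. It also comes before $f_{j+1}$. Thus monotonicity holds between different values of $j$ as well.
\end{proof}

We can now complete the labels. In the entry of $S$ for a chain $C$, we list the records of both rays, in order. For each record $A_j$ we store:
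\begin{itemize}
\item its rank on $C$;
\item a pointer to the entry of $S$ for $A_j$, or a mark saying that $S$ does not meet $A_j$;
\item for each type $\sigma$, a {\em threshold}: the least key $\alpha$ for which $(\sigma,\alpha)$ names $f_j$, or a token beyond $f_j$, on the ray of $S$ on $A_j$ with the same direction. If there is no such key we store $\infty$.
\end{itemize}
This takes $O(\ell^4)$ bits per record. By Lemma~\ref{lem:monotone}, given an address on that ray of $A_j$, the decoder can tell whether the token it names is at or beyond $f_j$ by comparing its key to the threshold.

\begin{lemma}
\label{lem:compare}
From the labels of $S$ and $Q$, the decoder can compare $x_C(S)$ with $x_C(Q)$ for every chain $C$ that meets both states. If the values differ, it can also find two addresses, one on each of the two rays containing the gap, that name the same token of the gap. At least one of the two types contains no letter $\tin$.
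\end{lemma}

\begin{proof}
We use downward induction on the level of $C$. Note first that the same conclusion is available for a chain known to meet only one of the states. Its first token is anchor~1 on the upper ray of the state that misses the chain, and anchor~4 on the lower ray of the other state.

The decoder tries to show that $x_C(S)<x_C(Q)$, as follows. It considers each color $A$ that is a record both of the upper ray of $S$ and of the lower ray of $Q$ on $C$; these are recognized by their ranks. Let $f$ be the least token of $(C\cap A)\setminus S$, and $g$ the greatest token of $C\cap A\cap Q$. These are the first tokens of color $A$ on the two rays.

By induction, or by the opening remark, the decoder knows whether $x_A(S)<x_A(Q)$. If not, then no token of $A$ lies in $Q\setminus S$, and $A$ is discarded. If so, it has two addresses for a token $y\in A\cap(Q\setminus S)$. Using the thresholds, it performs the {\em test of $S$}, whether $f\preceq y$, and the {\em test of $Q$}, whether $y\preceq g$. We claim that
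$$C\cap A\cap(Q\setminus S)\ne\emptyset\quad\Longleftrightarrow\quad f\preceq y\ \mbox{ or }\ y\preceq g.$$
Indeed, if $f\preceq y$ then $f\in Q\setminus S$, and if $y\preceq g$ then $g\in Q\setminus S$. Conversely, any token $z$ of the intersection satisfies $f\preceq z\preceq g$, and is comparable with $y$. Say that $A$ {\em succeeds} if at least one of its tests passes. The decoder also carries out all of this with $S$ and $Q$ exchanged.

A success proves the corresponding inequality. Conversely, suppose that $x_C(S)<x_C(Q)$ and that the gap contains a promoted token. The gap is an initial segment of both rays, so its color of least rank is a record of both, and this color succeeds. There are therefore two cases.

\smallskip
{\em No color succeeds, in either direction.} This is always the case at level $I$. The two prefixes contain the same promoted tokens, so the decoder compares the lengths of their tails. If these are equal we are done. Otherwise, say they are $u<v$. The gap consists of the tokens with offsets $u+1,\ldots,v$ in a single run. Choose $h$ as large as possible so that one of these offsets is divisible by $2^h$. Then $h<2^i$, where $i$ is the level of $C$. There is only one such offset, since one of any two consecutive multiples of $2^h$ is a multiple of $2^{h+1}$. Its token is thus the anchor with item number 2 and index $h$ on both rays. Both types are empty.

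\smallskip
{\em Some color succeeds,} say with $x_C(S)<x_C(Q)$. Let $A$ be the successful color of least rank. By the above, it has the least rank of any color in the gap. On either ray, the record following $A$ has smaller rank, and so first occurs beyond the gap. Hence every token of the gap satisfies the last condition in the definition of an address.

Consider the two addresses of the token $y$ on $A$. Let $N\in\{S,Q\}$ be a state whose type contains no $\tin$, and let $F$ be the other state. Write $(\sigma_N,\alpha_N)$ and $(\sigma_F,\alpha_F)$ for the addresses, and $j_N$ and $j_F$ for the indices of $A$ among the records of the two rays on $C$.

If the test of $F$ passes, let $z$ be the nearest token of $C\cap A$ at or before $y$, in the direction of the ray of $F$. The test shows that $z$ exists and lies in the gap. The two rays run in opposite directions, so $z$ has the addresses
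$$\bigl(\sigma_F\,\tin,\ (j_F,\alpha_F)\bigr)\qquad\mbox{and}\qquad\bigl(\sigma_N\,\tout,\ (j_N,\alpha_N)\bigr).$$
Both words are types, and the second contains no $\tin$.

If the test of $F$ fails, then the test of $N$ passes. Let $z$ be the nearest token of $C\cap A$ at or before $y$, in the direction of the ray of $N$. It lies in the gap, and has the address $(\sigma_N\,\tin,(j_N,\alpha_N))$ for $N$. From the viewpoint of $F$, it is the nearest token of $C\cap A$ at or beyond $y$. Since the test of $F$ failed, $y$ comes before the first token of color $A$ on the ray of $F$, so $z$ is that first token. Thus $z$ is the anchor for $F$ with item number 3 and index $j_F$, and its type for $F$ is empty.
\end{proof}

\begin{theorem}
\label{thm:main}
There is a distance labeling scheme that gives each state of a medium a label of $O(L\log n\log^5 L)$ bits, where $L=\log(n+\kappa)$.
\end{theorem}

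\begin{proof}
Choose the promotions and ranks so that the conclusions of Lemmas~\ref{lem:levels} and~\ref{lem:records} hold. The tails take $O(\ell L\log n)$ bits by~(\ref{eq:tails}). The names take $O(\ell K)$ bits by Lemma~\ref{lem:names}. The $O(\ell K)$ records take $O(\ell^4)$ bits each. The total is $O(\ell^5L\log n)$.

The decoder matches the entries by Lemma~\ref{lem:names}, compares the prefixes by Lemma~\ref{lem:compare}, and computes $|S\cap Q|$ by Lemma~\ref{lem:tails}. It returns $|S|+|Q|-2|S\cap Q|$.
\end{proof}

\begin{corollary}
\label{cor:median}
Median graphs have distance labels of $O(\log^2 n\,(\log\log n)^5)$ bits. The labels can be constructed in expected polynomial time, and decoded in polylogarithmic time.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:median}, $L=1+\log n$. The decoder takes time polynomial in the label length. Each ray has $2^{O(\ell^2)}=n^{o(1)}$ addresses, so the thresholds can be found by enumeration. We repeat the random choices until all labels are within the bound.
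\end{proof}

Randomness affects only the length of the labels. The decoded distance is always exact.

\section{General Media}

We now show that the dependence on $w$ in Corollary~\ref{cor:simple} is necessary. We extend to $k$ branches the recursive argument of Gavoille, Peleg, P\'erennes, and Raz~\cite{GPPR} for weighted binary trees. For this we need a small medium in which the distances among $k$ states can be chosen independently.

\begin{lemma}
\label{lem:gadget}
Let $k\ge3$, and let $m_{ij}=m_{ji}\in\{1,\ldots,M\}$ be given for $1\le i<j\le k$. There is a medium with at most $1+k^3M^2$ states and crossing width at most $k$, having states $T_1,\ldots,T_k$ at distance $kM$ from the root with $d(T_i,T_j)=2kM-2m_{ij}$.
\end{lemma}

\begin{proof}
Put $m_{ii}=kM-\sum_{j\ne i}m_{ij}>0$. For $i\le j$ create a {\em bundle} $E_{ij}=E_{ji}$, a sequence of $m_{ij}$ new elements. {\em Row} $i$ is the sequence of bundles $E_{i1},\ldots,E_{ik}$, and $T_i$ is the union of that row. The states are $\emptyset$ and the sets obtained as follows: choose a nonempty run of consecutive bundles in a row, and take a nonempty prefix of each end bundle and all of each inner bundle. Such a set is determined by its row and the last element taken from each end bundle, which gives the bound on the number of states. The distances are as stated once we know that the family is well-graded.

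Let $X$ and $Y$ be states. If no bundle meets both, shrink $X$ to $\emptyset$ from one end, and then grow $Y$. If exactly one bundle $E$ meets both, shrink $X$ from its two ends to $X\cap E$, adjust this prefix to $Y\cap E$, and then grow $Y$. Otherwise $X$ and $Y$ come from the same row, and both meet two consecutive bundles of it. Cut the row between these bundles. Among the states of this row that meet both bundles, the possible left parts form a chain under inclusion, with steps of one element, and so do the possible right parts. Any left part can be combined with any right part. So we can change one part and then the other. In each case only the elements of $X\triangle Y$ change, once each.

Two elements of one bundle are comparable under $\prec$, and two elements with no common row lie in no common state. A pairwise crossing set therefore uses distinct bundles, each two of which share a row. Such bundles either all lie in one row or number three.
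\end{proof}

\begin{theorem}
\label{thm:lower}
For $3\le w\le n^{1/8}$, every distance labeling scheme for media with at most $n$ states and crossing width at most $w$ uses labels of $\Omega(w\log^2 n/\log w)$ bits. Every scheme for all media with at most $n$ states uses labels of $\Omega(n^{1/3})$ bits.
\end{theorem}

\begin{proof}
Define an {\em $(h,M)$-instance} to be a complete $k$-ary tree of height $h$, with weights $m_{ij}\in\{1,\ldots,M\}$ on the pairs of children of each internal node. The {\em value} of two distinct leaves consists of the height $y$ of their lowest common ancestor, together with the weight $m$ of the two children that lead to them.

We turn an instance into a medium. Take a copy of the medium of Lemma~\ref{lem:gadget} for each internal node, on its own elements, and identify the root of the copy for the $i$th child with the state $T_i$ of its parent. The leaves correspond to the states $T_i$ of the lowest copies. Gluing at single states preserves well-gradedness. Tokens from different copies have nested or disjoint sets $H_t$, and so do not cross. The resulting medium has crossing width at most $k$, and at most $2k^{h+2}M^2$ states. Two leaves with value $(y,m)$ are at distance $2kMy-2m$, which determines both $y$ and $m$.

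Let $g(h,M)$ be the least number of distinct labels in a scheme that labels the leaves of all $(h,M)$-instances and decodes values. We claim that
\begin{equation}
\label{eq:rec}
g(h,M)^k\ \ge\ M^{k(k-1)/2}\,g(h-1,M^k).
\end{equation}
Take an optimal scheme for $(h,M)$-instances, and fix the weights at the top node. Given an $(h-1,M^k)$-instance, write each of its weights, less one, with $k$ digits in base $M$. Adding one to each digit gives $k$ instances with parameters $(h-1,M)$, which we hang below the top node. Label each leaf of the given instance by the $k$-tuple of labels of its copies. From two such tuples we can decode the height and every digit of the weight. So this is a scheme for $(h-1,M^k)$-instances, and it uses at least $g(h-1,M^k)$ tuples. On the other hand, a single tuple determines all the top weights, by decoding pairs of its components. The $M^{k(k-1)/2}$ choices of top weights therefore use disjoint sets of tuples. This proves~(\ref{eq:rec}).

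Since $g(0,M)=1$, induction on $h$ gives $\log g(h,M)\ge\frac12h(k-1)\log M$. Some label has at least $\log g(h,M)-1$ bits. For the first statement take $k=w$, $M=\lfloor n^{1/4}\rfloor$, and $h=\lfloor\log n/(8\log w)\rfloor\ge1$; the media then have at most $2n^{7/8}\le n$ states. For the second take $h=1$, $M=2$, and $k=\lfloor(n/8)^{1/3}\rfloor$.
\end{proof}

For comparison, there is a simple upper bound that does not depend on $w$.

\begin{theorem}
\label{thm:sqrt}
All media have distance labels of $O(\sqrt n\log n)$ bits.
\end{theorem}

\begin{proof}
In a rooted spanning tree, select the root and the states in the least common class of depths modulo $\lceil\sqrt n\,\rceil$. This selects $O(\sqrt n)$ states, and each state $S$ has a selected ancestor $S'$ within distance $O(\sqrt n)$. The label of $S$ holds the index of $S'$, the distances from $S$ and from $S'$ to all selected states, and the sets $S\setminus S'$ and $S'\setminus S$. A token contributes the same amount to $d(S,Q)$ as to $d(S,Q')+d(S',Q)-d(S',Q')$, unless it lies in both $S\triangle S'$ and $Q\triangle Q'$. In that case it is listed in both labels, which show its membership in all four sets, and the decoder corrects for it.
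\end{proof}

\section{Conclusions}

We have determined the length of distance labels for median graphs to within a power of $\log\log n$, and for median graphs of fixed dimension to within a constant factor. We have not shown that $O(\log^2 n)$ bits suffice in every dimension. Our construction spends up to $O(\log^2 n)$ bits on tails at each of $\log\log n$ levels, so even a better method of comparison would leave a gap. It would also be of interest to construct the labels in near-linear time.

For general media, Theorems~\ref{thm:lower} and~\ref{thm:sqrt} leave the exponent of $n$ between $1/3$ and $1/2$. A similar gap arises for unweighted planar graphs~\cite{GPPR}. Does well-gradedness provide enough structure to close it for media?

\raggedright
\end{document}
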